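\documentclass[letterpaper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}

\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}
\newcommand{\W}{\mathcal{W}}

\title{Minimum number of monotone subsequences in permutations:\\ Myers' conjecture for all $n$ and $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for all positive integers $n$ and $k$, every permutation of $[n]$ has at least
$\sum_{i=0}^{k-1}\binom{\floor{(n+i)/k}}{k+1}$ monotone subsequences of length $k+1$.
The bound is attained for every $n$ and $k$. This is the exact counting version of the
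Erd\H{o}s--Szekeres theorem, and it settles a conjecture of Myers from 2002 in full.
The proof is an elementary induction on $k$, based on a sharp inequality for the number of
independent sets in an ordered graph. We also determine all extremal permutations for every
$k\ge3$ and all sufficiently large $n$.
\end{abstract}

\section{Introduction}

The theorem of Erd\H{o}s and Szekeres~\cite{ES} guarantees a monotone subsequence of length $k+1$
in any permutation of $[n]=\{1,\dots,n\}$ as soon as $n>k^2$. How many such subsequences must there be?
This question appears in a paper of Myers~\cite{Myers}, who attributes it to Albert, Atkinson and Holton.
Following~\cite{Myers}, we write $m_k(\tau)$ for the number of monotone subsequences of length $k+1$ in
a permutation~$\tau$.

The natural candidate for the minimum is the permutation $\tau_k(n)$ obtained by cutting $1,2,\dots,n$
into $k$ intervals of lengths as equal as possible and listing the intervals from the highest to the lowest.
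For instance,
\[
\tau_3(10)=(7,8,9,10,\ 4,5,6,\ 1,2,3).
\]
A monotone subsequence of length $k+1$ in $\tau_k(n)$ has to stay inside one interval, so $m_k(\tau_k(n))$ equals
\[
\varphi_k(n):=\sum_{i=0}^{k-1}\binom{\floor{(n+i)/k}}{k+1}.
\]

\begin{conjecture}[Myers~\cite{Myers}]\label{con:myers}
For all positive integers $n$ and $k$, every permutation $\tau$ of $[n]$ satisfies $m_k(\tau)\ge m_k(\tau_k(n))$.
\end{conjecture}

Myers proved the case $k=2$ with the help of Goodman's formula~\cite{Goodman}.
Balogh, Hu, Lidick\'y, Pikhurko, Udvari and Volec~\cite{BHLPUV} proved the case $k=3$ for sufficiently large $n$.
Their proof combines a computer calculation in Razborov's flag algebras~\cite{Razborov} with a stability argument,
and they announced asymptotic results for $k=4$ and $k=5$ by the same method.
Samotij and Sudakov~\cite{SS} proved the conjecture when $k$ is sufficiently large and
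$n\le k^2+ck^{3/2}/\log k$, where $c>0$ is an absolute constant.
Bastos and Coregliano~\cite{BC} proved it asymptotically within the class of layered permutations.
See Yuster~\cite{Yuster} for a recent discussion and for the corresponding problem for words.

Our main result is that Conjecture~\ref{con:myers} is true, with no restriction on $n$ or $k$.

\begin{thm}\label{thm:main}
For all positive integers $n$ and $k$, every permutation of $[n]$ contains at least
\[
\binom{\floor{n/k}}{k+1}+\binom{\floor{(n+1)/k}}{k+1}+\dots+\binom{\floor{(n+k-1)/k}}{k+1}
\]
monotone subsequences of length $k+1$.
\end{thm}

The case $n=k^2+1$ is the Erd\H{o}s--Szekeres theorem. Letting $n$ tend to infinity gives the density
statement, which Myers posed as a separate conjecture.

\begin{cor}
For every fixed $k\ge1$, the minimum density of monotone subsequences of length $k+1$ in a permutation
of $[n]$ tends to $k^{-k}$ as $n\to\infty$.
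\end{cor}

Call a permutation $\tau$ of $[n]$ \emph{$k$-extremal} if $m_k(\tau)=\varphi_k(n)$. Let $\W_n^k$ be the set of
$k$-extremal permutations of $[n]$ whose monotone subsequences of length $k+1$ all have the same direction.
For $k\ge3$ and $n\ge k(2k-1)$, Myers~\cite{Myers} described $\W_n^k$ explicitly and showed that
$|\W_n^k|=2\binom{k}{n\bmod k}C_k^{2k-2}$, where $C_k$ is the $k$th Catalan number.
Our second result says that for large $n$ there are no other extremal permutations.

\begin{thm}\label{thm:extremal}
For every $k\ge3$ there is an $n_0(k)$ such that for $n\ge n_0(k)$, a permutation of $[n]$ is $k$-extremal
if and only if it belongs to $\W_n^k$.
\end{thm}

The case $k=3$ of Theorem~\ref{thm:extremal} is part of the main theorem of~\cite{BHLPUV}, and we use it as the
base of an induction. The proof of Theorem~\ref{thm:main} is self-contained and uses no computer.

Let us describe the idea. Seidenberg's proof~\cite{Seidenberg} of the Erd\H{o}s--Szekeres theorem labels
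each entry by two subsequence lengths. We label an entry instead by the number $f$ of smaller entries and
the number $g$ of larger entries to its left. A monotone subsequence of length $k$ on which both labels exceed $e$
can be extended to the left in more than $e$ ways, whichever its direction. So we apply the induction
hypothesis to the set $Z_e$ of entries with $f,g>e$, for every $e$. The extensions that this misses are
counted by an inequality for independent sets in ordered graphs. There is an error term from the entries near
the beginning of the permutation. However, this term is positive only when some $Z_e$ is larger than it is
in the extremal example, and then the convexity of $\varphi_{k-1}$ compensates for it.

The paper is organized as follows. In Section~\ref{sec:graphs} we pass to graphs and prove the inequality for
independent sets. In Section~\ref{sec:settings} we set up the induction, and in Section~\ref{sec:exact} we prove
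Theorem~\ref{thm:main}. Theorem~\ref{thm:extremal} is proved in Section~\ref{sec:stability}.

\section{Independent Sets in Ordered Graphs}\label{sec:graphs}

As in~\cite{BHLPUV}, the \emph{representation graph} of a permutation $\tau$ of $[n]$ has vertex set $[n]$, and two
positions $x<y$ are adjacent when $\tau(x)>\tau(y)$. We identify a subsequence with its set of positions.
Then increasing subsequences are independent sets and decreasing subsequences are cliques.
For $Z\subseteq[n]$, we let $m_k(Z)$ be the number of monotone $(k+1)$-subsets of $Z$.
For a graph $H$, we let $i_j(H)$ be the number of its independent sets of size $j$.

For integers $t$ and $j\ge0$, we use the convention
\[
\binom tj=0\qquad\textnormal{whenever } t<j, \textnormal{ including all negative } t.
\]
Thus $\binom tj$ is nonnegative and nondecreasing in $t$, and Pascal's rule
$\binom t{j+1}=\binom{t-1}{j+1}+\binom{t-1}j$ holds for every integer $t$. Summing it gives
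\begin{equation}\label{eq:tele}
\sum_{i=1}^{p}\binom{t-i}{j}=\binom{t}{j+1}-\binom{t-p}{j+1}\qquad(j,p\ge0).
\end{equation}
The left side of~\eqref{eq:tele} is nondecreasing in $t$. Hence
\begin{equation}\label{eq:convex}
\binom{t-p}{j}+\binom{t-q}{j}\le\binom tj+\binom{t-p-q}{j}\qquad(j\ge1,\ p,q\ge0).
\end{equation}

An \emph{ordered graph} is a graph with a linear order on its vertices. The \emph{back-degree} of a vertex is
the number of its neighbors that precede it. The next lemma is in the spirit of the Caro--Wei
bound~\cite{Caro,Wei}, which estimates the independence number by a sum over the degree sequence.
Here we estimate the number of independent sets of a given size.

\begin{lem}\label{lem:indep}
Let $H$ be an ordered graph in which each vertex $y$ has back-degree $b(y)$. For all integers $j\ge0$ and $s$,
\[
i_{j+1}(H)\ge\sum_{y\in V(H)}\binom{s-b(y)}{j}-j\binom{s+1}{j+1}.
\]
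\end{lem}

\begin{proof}
We use induction on the number of vertices, for all $j$ and $s$ simultaneously. The statement is clear if
$j=0$ or if $H$ has no vertices. Otherwise, let $v$ be the first vertex. Let $A$ be the set of neighbors of $v$, and let
$B=V(H)\setminus(A\cup\{v\})$. Then $i_{j+1}(H)=i_{j+1}(H-v)+i_j(H[B])$.

Deleting $v$ lowers the back-degrees in $A$ by one and does not change those in $B$. The back-degree of
$y$ in $H[B]$ is at most $b(y)$. So the induction hypothesis, applied with $s-1$ in place of $s$, gives
\begin{align*}
i_{j+1}(H-v)&\ge\sum_{y\in A}\binom{s-b(y)}{j}+\sum_{y\in B}\binom{s-1-b(y)}{j}-j\binom{s}{j+1},\\
i_j(H[B])&\ge\sum_{y\in B}\binom{s-1-b(y)}{j-1}-(j-1)\binom sj.
\end{align*}
Add these inequalities. By Pascal's rule, every $y\ne v$ contributes $\binom{s-b(y)}j$, and the remaining
terms sum to $\binom sj-j\binom{s+1}{j+1}$. Since $b(v)=0$, this is the required bound.
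\end{proof}

For $s\ge0$, Lemma~\ref{lem:indep} is an equality both for the edgeless graph on $s$ vertices and for the disjoint
union of $j$ cliques of size $s+1$. We need this sharpness in both cases, since the lemma will be applied to the
representation graph and to its complement.

We will also use the supporting lines of the convex function $\varphi_k$. Put $\varphi_k(0)=0$ and
\[
L_k(n,s)=n\binom sk-k^2\binom{s+1}{k+1}.
\]

\begin{lem}\label{lem:tangent}
Let $k\ge1$ and $n,s\ge0$ be integers.
\begin{enumerate}[(a)]
\item We have $\varphi_k(n)\ge L_k(n,s)$. Equality holds if $ks\le n\le k(s+1)$, and the inequality is strict if
$s\ge k$ and $n<ks$.
\item If $z=n-k(s+1)$ is positive, then
$\varphi_k(n)-L_k(n,s)\ge\binom{s}{k-1}\sum_{i=1}^{z}\ceil{i/k}$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $(s+1)\binom sk=(k+1)\binom{s+1}{k+1}$, both $\varphi_k(n)$ and $L_k(n,s)$ equal $k\binom{s+1}{k+1}$ at
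$n=k(s+1)$. Their increments are
\begin{equation}\label{eq:increment}
\varphi_k(t+1)-\varphi_k(t)=\binom{\floor{t/k}}{k}\qquad\textnormal{and}\qquad L_k(t+1,s)-L_k(t,s)=\binom sk.
\end{equation}
The first increment is at most the second for $t<ks$, equal to it for $ks\le t<k(s+1)$, and at least the second
for $t\ge k(s+1)$. If $s\ge k$, it is strictly smaller at $t=ks-1$. This proves~(a).
In~(b), the difference equals $\sum_{i=1}^z\bigl[\binom{s+\ceil{i/k}}{k}-\binom sk\bigr]$, and by~\eqref{eq:tele} the
$i$th term is at least $\ceil{i/k}\binom s{k-1}$.
\end{proof}

\section{Induction Settings}\label{sec:settings}

In this section and the next, we fix $k\ge2$ and a permutation $\tau$ of $[n]$ with representation graph $G$.
We write
\[
\ell=k-1\qquad\textnormal{and}\qquad m=\floor{n/k}.
\]
For $y\in[n]$, let
\[
f(y)=|\{x<y:\tau(x)<\tau(y)\}|\qquad\textnormal{and}\qquad g(y)=|\{x<y:\tau(x)>\tau(y)\}|,
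\]
so that $f(y)+g(y)=y-1$. By transitivity, for $x<y$ we have
\begin{equation}\label{eq:mono}
f(x)<f(y)\ \textnormal{ if } xy\notin E(G),\qquad\qquad g(x)<g(y)\ \textnormal{ if } xy\in E(G).
\end{equation}
For a nonempty set $C\subseteq[n]$, let $f(C)$ and $g(C)$ be the minima of $f$ and of $g$ on $C$.
For integers $e,d\ge0$, define
\begin{align*}
Z_e&=\{y\in[n]: f(y)>e \textnormal{ and } g(y)>e\},\\
P_d&=|\{C: C \textnormal{ is an increasing $k$-set with } f(C)>g(C)+d\}|,\\
Q_d&=|\{C: C \textnormal{ is a decreasing $k$-set with } g(C)>f(C)+d\}|.
\end{align*}
Replacing each $\tau(y)$ by $n+1-\tau(y)$ exchanges $f$ with $g$ and $P_d$ with $Q_d$, and it preserves $Z_e$.
For example, if $\tau=\tau_k(km)$ and $e<m$, then $Z_e$ is obtained by deleting the first of the $k$ increasing runs and
the first $e+1$ entries of each of the other runs.

\begin{lem}\label{lem:split}
We have $m_k(\tau)=\sum_{e\ge0}m_\ell(Z_e)+\sum_{d\ge0}(P_d+Q_d)$.
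\end{lem}

\begin{proof}
We count monotone $(k+1)$-sets according to their last $k$ elements. Let $C$ be an increasing $k$-set.
By~\eqref{eq:mono}, the minimum $f(C)$ is attained at the first element of $C$. So the number of ways to extend $C$
to the left is
\[
f(C)=\min\{f(C),g(C)\}+\max\{f(C)-g(C),0\}.
\]
The first term is the number of $e\ge0$ with $C\subseteq Z_e$. The second is the number of $d\ge0$ for which
$C$ is counted by $P_d$. Decreasing sets are treated symmetrically.
\end{proof}

Next we bound $P_d$ from below. The bound involves the following two counts:
\[
p_e(y)=|\{x>y: g(x)\le e\}|\qquad\textnormal{and}\qquad q_e(y)=|\{x>y: f(x)\le e\}|.
\]

\begin{lem}\label{lem:column}
Let $d\ge0$ and $s=m-1-d$. Then
\[
P_d\ge\sum_{y:\,f(y)>d}\binom{s-g(y)}{\ell}-\ell\binom{s+1}{k}
-\sum_{y:\,d<f(y)\le d+g(y)}\binom{s-g(y)-p_{f(y)-1-d}(y)}{\ell}.
\]
The same inequality holds for $Q_d$, with $f$ and $g$ exchanged and with $q$ in place of $p$.
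\end{lem}

\begin{proof}
By symmetry, it is enough to consider $P_d$. Choose a linear order $\prec$ on $[n]$ in which $g$ is nondecreasing.
If $x\prec y$ and $xy\in E(G)$, then $x<y$ by~\eqref{eq:mono}. Hence
\begin{equation}\label{eq:back}
\textnormal{every vertex $y$ has at most $g(y)$ neighbors $x$ with $x\prec y$.}
\end{equation}
Call a vertex $h$ a \emph{leader} if $f(h)>g(h)+d$, and let $h_1\prec\dots\prec h_N$ be the leaders. For $r\in[N]$, let
\[
U_r=\{y: h_r\prec y,\ \ h_ry\notin E(G),\ \ f(y)>g(h_r)+d\}.
\]
If we add $h_r$ to an independent $\ell$-subset of $U_r$, we obtain an increasing $k$-set $C$ with $g(C)=g(h_r)$ and
$f(C)>g(h_r)+d$. The $\prec$-first element of $C$ is $h_r$, so different values of $r$ give different sets.
Thus $P_d\ge\sum_r i_\ell(G[U_r])$. Let $b_r(y)$ be the back-degree of $y$ in $G[U_r]$, ordered by $\prec$.
We apply Lemma~\ref{lem:indep} to this graph, with $j=\ell-1$ and with $s-r$ in place of $s$. This gives
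\begin{equation}\label{eq:P1}
P_d\ge\sum_{r=1}^N\sum_{y\in U_r}\binom{s-r-b_r(y)}{\ell-1}-(\ell-1)\sum_{r=1}^N\binom{s+1-r}{\ell}.
\end{equation}

Only vertices with $f(y)>d$ occur in the sets $U_r$. Fix such a vertex $y$, and let
\[
I(y)=\{r\in[N]: h_r\prec y \textnormal{ and } f(y)>g(h_r)+d\}.
\]
Since $g(h_r)$ is nondecreasing in $r$, the set $I(y)$ is an initial segment of $[N]$. We have $y\in U_r$
exactly when $r\in I(y)$ and $h_r$ is not adjacent to $y$. Let $\lambda(y)$ be the number of such indices $r$.
If $r$ is the $i$th of them, then exactly $r-i$ of $h_1,\dots,h_r$ are neighbors of $y$. These neighbors precede $y$
in $\prec$ and lie outside $U_r$. So~\eqref{eq:back} gives $b_r(y)\le g(y)-(r-i)$, that is,
$s-r-b_r(y)\ge s-g(y)-i$. By~\eqref{eq:tele}, the total contribution of $y$ to the double sum in~\eqref{eq:P1} is at least
\begin{equation}\label{eq:contribution}
\sum_{i=1}^{\lambda(y)}\binom{s-g(y)-i}{\ell-1}=\binom{s-g(y)}{\ell}-\binom{s-g(y)-\lambda(y)}{\ell}.
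\end{equation}
It remains to estimate the subtracted term in~\eqref{eq:contribution}.

Suppose first that $y$ is a leader, say $y=h_r$. Then $I(y)=\{1,\dots,r-1\}$, so $\lambda(y)\ge r-1-g(y)$
by~\eqref{eq:back}. The subtracted term is therefore at most $\binom{s+1-r}{\ell}$. These terms for all leaders, together
with the term subtracted in~\eqref{eq:P1}, add up to at most
\[
\ell\sum_{r=1}^N\binom{s+1-r}{\ell}\le\ell\binom{s+1}{k}.
\]

Now suppose that $y$ is not a leader, so $d<f(y)\le d+g(y)$. Put $e=f(y)-1-d$, and note that $0\le e<g(y)$.
Consider any $x>y$ with $g(x)\le e$. Since $g(x)<g(y)$, we have $x\prec y$, and~\eqref{eq:mono} shows that $x$ is not
adjacent to $y$. Using~\eqref{eq:mono} once more, we get
\[
f(x)>f(y)>e+d\ge g(x)+d.
\]
Thus $x$ is a leader $h_r$, and $y\in U_r$. It follows that $\lambda(y)\ge p_e(y)$, which gives the last sum in the
statement.
\end{proof}

\section{Exact Result}\label{sec:exact}

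We now add up the estimates of the previous section. For $y\in Z_e$, put $t_e(y)=m+1-y+e$, and define the error term
\[
R_e=\sum_{y\in Z_e}\binom{t_e(y)-p_e(y)-q_e(y)}{\ell}.
\]
Every $y\in Z_e$ satisfies $y-1=f(y)+g(y)\ge2e+2$. So if $y$ is the $r$th smallest element of $Z_e$, then
$y\ge 2e+2+r$ and
\begin{equation}\label{eq:t}
t_e(y)\le m-1-e-r.
\end{equation}
In particular, $t_e(y)$ is negative when $e\ge m$.

\begin{prop}\label{prop:sum}
We have
\begin{equation}\label{eq:main}
m_k(\tau)\ge\varphi_k(n)+\sum_{e=0}^{m-1}\Bigl(m_\ell(Z_e)-L_\ell(|Z_e|,m-1-e)-R_e\Bigr).
\end{equation}
\end{prop}

\begin{proof}
Write $T=\binom{m+1}{k+1}$, $\mu(y)=\min\{f(y),g(y)\}$ and $\nu(y)=\max\{f(y),g(y)\}$. By~\eqref{eq:tele}, we have
$\sum_{i\ge0}\binom{m-i}{k}=T$, where the terms with $i\ge m$ vanish. A vertex $y$ lies in $Z_e$ exactly when
$e<\mu(y)$. So~\eqref{eq:tele} gives
\begin{equation}\label{eq:sumL}
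\Lambda:=\sum_{e=0}^{m-1}L_\ell(|Z_e|,m-1-e)=\sum_{y=1}^n\left[\binom mk-\binom{m-\mu(y)}{k}\right]-\ell^2T.
\end{equation}

Next we sum Lemma~\ref{lem:column} over all $d\ge0$. The substitution $e=f(y)-1-d$ is a bijection from the pairs
$(y,d)$ with $0\le d<f(y)\le d+g(y)$ to the pairs $(y,e)$ with $y\in Z_e$, and it turns $m-1-d-g(y)$ into $t_e(y)$.
Using~\eqref{eq:tele} and $f(y)+g(y)=y-1$, we obtain
\begin{align}
\sum_{d\ge0}P_d&\ge\sum_{y=1}^n\left[\binom{m-g(y)}{k}-\binom{m+1-y}{k}\right]-\ell T
-\sum_{e=0}^{m-1}\sum_{y\in Z_e}\binom{t_e(y)-p_e(y)}{\ell},\label{eq:sumP}\\
\sum_{d\ge0}Q_d&\ge\sum_{y=1}^n\left[\binom{m-f(y)}{k}-\binom{m+1-y}{k}\right]-\ell T
-\sum_{e=0}^{m-1}\sum_{y\in Z_e}\binom{t_e(y)-q_e(y)}{\ell}.\label{eq:sumQ}
\end{align}
Here the terms with $e\ge m$ were omitted, as they vanish by~\eqref{eq:t}.
By~\eqref{eq:convex}, the two double sums add up to at most
\begin{equation}\label{eq:double}
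\sum_{e=0}^{m-1}R_e+\sum_{y=1}^n\sum_{e=0}^{\mu(y)-1}\binom{t_e(y)}{\ell}
=\sum_{e=0}^{m-1}R_e+\sum_{y=1}^n\left[\binom{m-\nu(y)}{k}-\binom{m+1-y}{k}\right].
\end{equation}
The equality follows from~\eqref{eq:tele}, because $t_e(y)=m-\nu(y)-(\mu(y)-e)$.

Add~\eqref{eq:sumL}, \eqref{eq:sumP} and~\eqref{eq:sumQ}, and apply~\eqref{eq:double}. The numbers $\mu(y),\nu(y)$ are
$f(y),g(y)$ in some order, so the four binomial coefficients containing them cancel. What remains is
\[
\Lambda+\sum_{d\ge0}(P_d+Q_d)\ge n\binom mk-\sum_{y=1}^n\binom{m+1-y}{k}-(\ell^2+2\ell)T-\sum_{e=0}^{m-1}R_e.
\]
The sum over $y$ is at most $T$, and $\ell^2+2\ell+1=k^2$. Moreover, $n\binom mk-k^2T=L_k(n,m)=\varphi_k(n)$ by
Lemma~\ref{lem:tangent}(a). Hence
\[
\sum_{d\ge0}(P_d+Q_d)\ge\varphi_k(n)-\Lambda-\sum_{e=0}^{m-1}R_e,
\]
and~\eqref{eq:main} follows from Lemma~\ref{lem:split}.
\end{proof}

The last step is to show that $R_e$ is at most the gap between $\varphi_\ell$ and its supporting line.

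\begin{lem}\label{lem:error}
Let $0\le e\le m-1$ and $s=m-1-e$. Then
\[
R_e\le\varphi_\ell(|Z_e|)-L_\ell(|Z_e|,s).
\]
If equality holds and $s\ge\ell\ge2$, then $\ell s\le|Z_e|\le\ell(s+1)$.
\end{lem}

\begin{proof}
Put $z=|Z_e|-\ell(s+1)=|Z_e|-\ell m+\ell e$, and let $y$ be the $r$th smallest element of $Z_e$. Every $x>y$ outside
$Z_e$ is counted by $p_e(y)$ or by $q_e(y)$. Therefore
\[
p_e(y)+q_e(y)\ge(n-y)-(|Z_e|-r).
\]
Since $n-m\ge\ell m$ and $e\le\ell e$, it follows that
\[
t_e(y)-p_e(y)-q_e(y)\le|Z_e|-(n-m)+e+1-r\le z+1-r.
\]
By~\eqref{eq:t}, the left side is also at most $s-r$. So it is at most $\min\{z,s\}+1-r$, and summing over $r$ gives
\[
R_e\le\sum_{i=1}^{\min\{z,s\}}\binom i\ell.
\]
If $z\le0$, then $R_e=0$, and both assertions follow from Lemma~\ref{lem:tangent}(a). Suppose that $z>0$.
For $1\le i\le s$ we have
\[
\binom i\ell=\frac i\ell\binom{i-1}{\ell-1}\le\ceil{\frac i\ell}\binom{s}{\ell-1},
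\]
so the required inequality follows from Lemma~\ref{lem:tangent}(b). If $s\ge\ell\ge2$, then the last comparison is
strict for $i=1$, so equality is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $k$. Every pair of entries is monotone, so $m_1(\tau)=\binom n2=\varphi_1(n)$. Let $k\ge2$.
The induction hypothesis, applied to the pattern of $\tau$ on $Z_e$, gives $m_\ell(Z_e)\ge\varphi_\ell(|Z_e|)$; this also
holds when $Z_e$ is empty. By Lemma~\ref{lem:error}, every term of the sum in~\eqref{eq:main} is nonnegative.
Hence $m_k(\tau)\ge\varphi_k(n)$.
\end{proof}

If $\tau$ is $k$-extremal, then all terms of the sum in~\eqref{eq:main} must vanish. Looking at the term $e=0$ and
using the second part of Lemma~\ref{lem:error}, we obtain the following.

\begin{prop}\label{prop:equality}
Let $k\ge3$ and $m\ge k$. If $\tau$ is $k$-extremal, then $m_\ell(Z_0)=\varphi_\ell(|Z_0|)$ and
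$\ell(m-1)\le|Z_0|\le\ell m$.
\end{prop}

\section{Stability and Extremal Permutations}\label{sec:stability}

In this section we prove Theorem~\ref{thm:extremal}. We use Proposition~\ref{prop:equality} to show that the
representation graph of an extremal permutation, or its complement, is close to a balanced complete $k$-partite graph.
We then finish by the stability method of Simonovits~\cite{Simonovits}, along the lines of~\cite[Section~5]{BHLPUV}.
The following inequality controls the neighborhood of a single vertex.

\begin{lem}\label{lem:vertex}
Let $k\ge3$ and $x\in[0,1]^k$. Then
\[
F(x):=\sum_{i=1}^k(1-x_i)^k+k!\prod_{i=1}^kx_i\ge1,
\]
with equality only if one coordinate of $x$ is $0$ and all the others are $1$.
\end{lem}

\begin{proof}
Choose $\xi$ uniformly from the simplex $\Delta=\{\xi\in[0,1]^k:\sum_i\xi_i\le1\}$, which has volume $1/k!$.
The event $\xi_i\ge x_i$ has probability $(1-x_i)^k$. If none of these $k$ events occurs, then $\xi$ lies in the box
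$\prod_i[0,x_i]$, and this has probability at most $k!\prod_ix_i$. The union bound gives $F(x)\ge1$.

Suppose that equality holds. Then any two of the $k$ events intersect in a null set, so $x_i+x_j\ge1$ for all $i\ne j$.
Hence $\sum_ix_i\ge k/2>1$. If all $x_i$ were positive, a part of the box of positive volume would lie outside $\Delta$,
and the inequality would be strict. So some $x_i$ is $0$, and then all the other coordinates are $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extremal}]
We use induction on $k$. By~\cite[Theorem~4]{BHLPUV}, for sufficiently large $n$ every $3$-extremal permutation
of $[n]$ belongs to $\W_n^3$. So let $k\ge4$, and let $\tau$ be a $k$-extremal permutation of $[n]$. We keep the notation
of Section~\ref{sec:settings}. Asymptotic notation refers to $n\to\infty$ with $k$ fixed, and all estimates are uniform
in $\tau$.

By Proposition~\ref{prop:equality}, the pattern of $\tau$ on $Z_0$ is $\ell$-extremal and has length at least $\ell(m-1)$.
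By the induction hypothesis, all monotone $k$-subsets of $Z_0$ have the same direction. By symmetry, we may assume that
they are increasing. We will show that $G$ is $k$-partite. Then $\tau$ has no decreasing subsequence of length $k+1$, and
so $\tau\in\W_n^k$.

Applying Theorem~\ref{thm:main} after deleting one entry of $\tau$, and using~\eqref{eq:increment}, we see that
\begin{equation}\label{eq:degree}
\textnormal{every vertex lies in at most $\binom mk$ monotone $(k+1)$-sets.}
\end{equation}
Given a partition of $[n]$, call a pair of vertices \emph{wrong} if it is an edge inside a part or a non-edge between
two parts.

\begin{claim}\label{cl:stable}
There is a partition $[n]=V_1\cup\dots\cup V_k$ with $|V_i|=m+O(1)$ for all $i$ and with $o(m^2)$ wrong pairs.
\end{claim}

\begin{proof}
Group the elements of $Z_0$ by the length of the longest decreasing subsequence of $Z_0$ ending at them. This partitions
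$Z_0$ into independent sets $V_1,\dots,V_\ell$. By convexity,
\[
\varphi_\ell(|Z_0|)\le\sum_{i=1}^\ell\binom{|V_i|}{k}\le m_\ell(Z_0)=\varphi_\ell(|Z_0|),
\]
so equality holds throughout. If a largest part had at least two more elements than another part, then transferring one
element between them would strictly decrease the middle sum, which is impossible. Hence $|V_i|\in\{m-1,m\}$ for all
$i\le\ell$. Also, every independent $k$-subset of $Z_0$ lies in a single part. So a vertex of $Z_0$ has fewer than $\ell$
non-neighbors in each of the other parts of $Z_0$.

Let $V_k=[n]\setminus Z_0$, so that $|V_k|=m+O(1)$. Call a monotone $(k+1)$-set \emph{mixed} if it meets both $Z_0$ and
$V_k$. A vertex of $Z_0$ lies in at least $\binom{m-2}{k}$ independent $(k+1)$-sets inside its own part. By~\eqref{eq:degree},
it lies in $O(m^{k-1})$ mixed sets. So there are $O(m^k)$ mixed sets in total.

For $w\in V_k$ and $i\le\ell$, let $a_i(w)$ be the number of non-neighbors of $w$ in $V_i$. Any $k$ of them form a mixed set
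together with $w$, so
\[
\sum_{w\in V_k}\binom{a_i(w)}{k}=O(m^k).
\]
By convexity, $\sum_wa_i(w)=O(m^{2-1/k})$. Furthermore, only $O(1)$ vertices $w\in V_k$ have $a_i(w)>m/4$ for some $i$.
If an edge inside $V_k$ avoids these vertices, then its ends have at least $m/2-1$ common neighbors in each of
$V_1,\dots,V_\ell$. Choosing one vertex from each of these parts in turn, we extend the edge to $\Omega(m^{k-1})$ mixed
cliques, each of which meets $V_k$ in exactly that edge. Hence $V_k$ spans $O(m)$ edges. Altogether there are
$O(m^{2-1/k})$ wrong pairs.
\end{proof}

\begin{claim}\label{cl:degree}
There is a partition $[n]=V_1'\cup\dots\cup V_k'$ with $|V_i'|=m+o(m)$ for all $i$ in which every vertex belongs to
$o(m)$ wrong pairs.
\end{claim}

\begin{proof}
Take the partition from Claim~\ref{cl:stable}. For a vertex $v$, let $x_i$ be the proportion of vertices of $V_i$ adjacent to $v$.
We count the sets formed by $v$ and $k$ of its non-neighbors in one part, and the sets formed by $v$ and one of its neighbors
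in each part. Since there are $o(m^2)$ wrong pairs, all but $o(m^k)$ of these sets are monotone. Thus $v$ lies in at least
$(F(x)-o(1))m^k/k!$ monotone $(k+1)$-sets, and~\eqref{eq:degree} gives $F(x)\le1+o(1)$.

By Lemma~\ref{lem:vertex} and the compactness of $[0,1]^k$, there is an index $i$ such that $x_i=o(1)$ and $x_j=1-o(1)$ for
all $j\ne i$, uniformly in $v$. Put $v$ into $V_i'$. A vertex that changes its part was in $\Omega(m)$ wrong pairs, so only
$o(m)$ vertices do so. The claim follows.
\end{proof}

Let $b$ be the number of edges inside the parts $V_i'$. Each such edge lies in at most $(1+o(1))m^{k-1}/(k-1)!$ subsets
of size $k+1$ of its part. Since $\sum_i\binom{|V_i'|}{k+1}\ge\varphi_k(n)$, we get
\[
i_{k+1}(G)\ge\varphi_k(n)-(1+o(1))\frac{b\,m^{k-1}}{(k-1)!}.
\]
On the other hand, by Claim~\ref{cl:degree}, each such edge extends to $(1-o(1))m^{k-1}$ cliques of size $k+1$ having one
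vertex in every other part. Different edges give different cliques. Therefore
\[
\varphi_k(n)=m_k(\tau)\ge\varphi_k(n)+\left(1-\frac{1}{(k-1)!}-o(1)\right)b\,m^{k-1}.
\]
For large $n$ this forces $b=0$, so $G$ is $k$-partite.
\end{proof}

\section{Conclusion}

Theorem~\ref{thm:main} determines the minimum number of monotone subsequences for all values of the parameters, and
Theorem~\ref{thm:extremal} identifies the minimizers when $k\ge3$ and $n$ is large. We have not determined the smallest
possible $n_0(k)$. Myers~\cite{Myers} conjectured that the conclusion of Theorem~\ref{thm:extremal} holds for all
$n\ge k(2k-1)$, except when $k=3$ and $n=16$.

Two extensions are not covered by our argument. Bastos and Coregliano~\cite{BC} stated a version of the density conjecture
in which the increasing and the decreasing subsequences have different lengths. Samotij and Sudakov~\cite{SS} asked whether
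$\varphi_k(n)$ is also the minimum total number of chains and antichains of size $k+1$ in an arbitrary $n$-element poset.
Lemma~\ref{lem:indep} holds for all graphs, but Lemmas~\ref{lem:split} and~\ref{lem:column} use the transitivity of both the
increasing and the decreasing relation.

\end{document}
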